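\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The H\"older threshold for hypoellipticity]{Hypoellipticity in the infinitely degenerate regime: the H\"older threshold and a classification in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{infinite degeneracy, hypoellipticity, nonnegative characteristic form, H\"older continuity, drift.}

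\begin{abstract}
We give a necessary and sufficient condition for the hypoellipticity of an arbitrary second order operator with smooth real coefficients and nonnegative characteristic form, assuming only that its first and second order parts have no common zero. Such an operator is hypoelliptic if and only if the continuous solutions of the homogeneous equation are H\"older continuous with some fixed exponent. The exponent may even tend to zero with the radius $r$ of the ball, provided that it is not $O(r)$, and this threshold is sharp. In the plane we obtain a geometric classification: the operator is hypoelliptic if and only if no arc is tangent to both the diffusion and the drift. We also remove the auxiliary hypotheses from a theorem of Korobenko and Sawyer, and extend it to operators with drift.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study operators of the form
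\begin{equation}\label{L}
L=-\nabla^{\tr}A(x)\nabla+b(x)\cdot\nabla+c(x)
\end{equation}
on an open set $\Omega\subset\R^n$. The coefficients are smooth and real, and $A=(a_{ij})$ is symmetric and nonnegative semidefinite. The operator is \emph{hypoelliptic} if every distribution $u$ is smooth on each open set where $Lu$ is smooth. In the finite type regime this property is governed by the vector fields
\[
X_0=b\cdot\nabla,\qquad X_i=\sum_{j=1}^n a_{ij}\partial_j,\quad 1\le i\le n.
\]
If their iterated brackets span at every point, then $L$ is hypoelliptic. This is due to H\"ormander \cite{Ho} for sums of squares, and to Ole\u{\i}nik and Radkevi\v{c} \cite{OlRa} in general. The converse holds when the coefficients are analytic and the fields have no common zero \cite{Der,OlRa}. For self-adjoint operators, Fefferman and Phong \cite{FePh} characterized the stronger property of subellipticity by the size of subunit balls.

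For smooth coefficients the brackets no longer decide the question. Let $f$ be smooth, even, and positive and increasing on $(0,\infty)$. Fedi\u{\i} \cite{Fe} showed that $\partial_1^2+f(x_1)^2\partial_2^2$ is hypoelliptic however fast $f$ vanishes at $0$. Kusuoka and Stroock \cite{KuStr} showed that $\partial_1^2+\partial_2^2+f(x_1)^2\partial_3^2$ is hypoelliptic exactly when $x_1\ln f(x_1)\to0$. These two examples were developed by Morimoto \cite{Mor}, Hoshiro \cite{Hos}, Koike \cite{Koi}, Bell and Mohammed \cite{BeMo}, Morimoto and Morioka \cite{MoMo}, Kohn \cite{Koh}, Christ \cite{Chr}, Korobenko and Rios \cite{KoRi}, and Akhunov, Korobenko and Rios \cite{AkKoRi}, among others.

The sufficient conditions in this literature rest mostly on logarithmic estimates or on a product structure. The necessary conditions rest on separation of variables or, as in Amano \cite{Ama}, on a failure of controllability. The two meet only for special families of operators. Christ \cite{Chr2} suggested that a metric on phase space might give a general answer, but its definition requires an effective symbol, which is not available in general. We know of no earlier condition that is necessary and sufficient for operators \eqref{L} without structural assumptions, even when $n=2$.

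Our starting point is the paper \cite{KoSa} of Korobenko and Sawyer, which treats matrices comparable to a diagonal matrix of Grushin type. They prove a small Sobolev gain for each of the conjugates $\Lambda_sL\Lambda_{-s}$, where $\Lambda_s=(1-\Delta)^{s/2}$, and then bootstrap. To control the conjugates they decompose $A$ into squares of $C^{2,\delta}$ vector fields and a quasiconformal block, which requires differential inequalities for the entries of $A$. A separate line of work adapts the methods of De Giorgi and Moser to obtain boundedness and continuity of weak solutions in the infinite regime; see \cite{KoRiSaSh}.

We show that the conjugates are never needed. A small gain for the single equation $Lu=0$ already implies hypoellipticity, whatever the matrix $A$ and the drift $b$. Hypoellipticity thus becomes a question about the modulus of continuity of solutions, and there is an exact threshold. In two dimensions we go further and read the answer from the coefficients.

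Several of our tools are classical. That a large zero order term yields finitely many derivatives goes back to Ole\u{\i}nik (see \cite{OlRa}) and to Kohn and Nirenberg \cite{KoNi}. Iterating a resolvent identity across nested shells is familiar from Fr\"ohlich and Spencer \cite{FrSp}. We also use the exponential weights of Agmon \cite{Agm} and the subelliptic multipliers of Kohn \cite{Koh2}, and our cutoff functions in the plane follow \cite{Fe,Koh}. The step that joins these tools is an interpolation, which transfers a gain at one level of regularity to all the levels on which a local inverse is bounded.

\section{Statement of main hypoellipticity theorems}

Throughout, $L$ is as in \eqref{L}, $L^{\tr}$ is its transpose, and functions are real valued. We write $\|\cdot\|_s$ for the norm of $H^s$, $\|\cdot\|$ for the norm of $L^2$, and
\[
\Gamma(u,v)=A\nabla u\cdot\nabla v,\qquad \Gamma(v)=\Gamma(v,v),\qquad \E(v)=\int\Gamma(v)\,dx.
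\]

\begin{definition}
The operator $L$ is \emph{totally degenerate} at $x$ if $A(x)=0$ and $b(x)=0$.
\end{definition}

Since $A\ge0$, the derivatives of $A$ vanish wherever $A$ does. So this notion is the same for the divergence and nondivergence forms of $L$.

\begin{definition}
Let $U\Subset\Omega$ be open and let $r>0$ be small. We denote by $\alpha_U(r)$ the supremum of those $\alpha\in(0,1)$ for which the following holds: for each $x\in U$, every continuous distribution solution of $Lu=0$ in $B(x,r)$ belongs to $C^\alpha_{\rm loc}(B(x,r/2))$. We define $\sigma_U(r)$ in the same way, with solutions in $L^2_{\rm loc}$ and with $H^\alpha_{\rm loc}$ in place of $C^\alpha_{\rm loc}$. The supremum of the empty set is $0$.
\end{definition}

\begin{theorem}\label{HOL}
Suppose that $L$ is nowhere totally degenerate. Then the following are equivalent.
\begin{enumerate}
\item $L$ is hypoelliptic in $\Omega$.
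\item For every $U\Subset\Omega$ we have $\limsup_{r\to0}\alpha_U(r)/r=\infty$.
\item For every $U\Subset\Omega$ we have $\limsup_{r\to0}\sigma_U(r)/r=\infty$.
\item $L^{\tr}$ is hypoelliptic in $\Omega$.
\end{enumerate}
When they hold, $Lu\in H^s_{\rm loc}$ implies $u\in H^s_{\rm loc}$, on every open subset of $\Omega$ and for every real $s$.

In particular, $L$ is hypoelliptic if and only if there is $\alpha>0$ such that every continuous solution of $Lu=0$, in any open subset of $\Omega$, is locally of class $C^\alpha$.
\end{theorem}

There is thus no intermediate regularity. Either all solutions are smooth, or on some relatively compact set the best H\"older exponent at scale $r$ is $O(r)$. The borderline operator of Kusuoka and Stroock shows that this is the exact threshold.

\begin{proposition}\label{sharp}
The operator $L=-\partial_1^2-\partial_2^2-e^{-2/|x_1|}\partial_3^2$ is not hypoelliptic in $\R^3$, but $\alpha_U(r)\ge r/32$ for all $U\Subset\R^3$ and $0<r\le1$.
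\end{proposition}

\begin{remark}
The hypotheses of Theorem \ref{HOL} cannot be dropped. The operator $x\partial_x-\frac12$ on $\R$ is totally degenerate at $0$. Its null solutions are the combinations of $x_+^{1/2}$ and $x_-^{1/2}$, so it satisfies (2) but not (1). The characteristic form of Kannai's operator $\partial_t+t\partial_x^2$ changes sign, and this operator satisfies (1) but not (4); see \cite{Kan}.
\end{remark}

We turn to the plane. A regular $C^1$ arc is called \emph{invariant} if $X_0,X_1,X_2$ are tangent to it at each of its points. The zero vector counts as tangent.

\begin{theorem}\label{PLANE}
If $n=2$, the following are equivalent.
\begin{enumerate}
\item $L$ is nowhere totally degenerate, and is hypoelliptic in $\Omega$.
\item $L+q$ is hypoelliptic in $\Omega$ for every real $q\in C^\infty(\Omega)$.
\item $L$ is nowhere totally degenerate, and $\Omega$ contains no invariant arc.
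\end{enumerate}
\end{theorem}

For example, let $a(t,y)\ge0$ and $\beta(t,y)$ be arbitrary smooth real functions. Then $\partial_t^2+a\partial_y^2+\beta\partial_y$ is hypoelliptic if and only if $a$ and $\beta$ do not both vanish identically on a segment parallel to the $t$ axis. Likewise $\partial_t-a\partial_y^2$ is hypoelliptic if and only if $a$ vanishes identically on no such segment. Rates of vanishing play no role. Theorem \ref{PLANE} has no direct analogue in three dimensions, since the operator in Proposition \ref{sharp} has no invariant curve or surface.

The sufficiency in Theorem \ref{PLANE} comes from a criterion that is valid in all dimensions. It is in the spirit of the main theorem of \cite{Chr}, but it involves neither a sum of squares nor a pseudodifferential operator.

\begin{definition}
A nonnegative function $V\in C^\infty(\Omega)$ is a \emph{subelliptic multiplier} if each point has a neighbourhood $U$ and constants $0<\varepsilon\le1$ and $C$ such that $\|Vu\|_\varepsilon\le C(\|Lu\|+\|u\|)$ for all $u\in C_0^\infty(U)$.
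\end{definition}

\begin{theorem}\label{WEIGHT}
Let $L$ be nowhere totally degenerate, and let $V$ be a subelliptic multiplier. Suppose that each $x\in\Omega$ has arbitrarily small neighbourhoods $U$ carrying a function $\psi\in C_0^\infty(U)$, equal to $1$ near $x$, with the following property. For each $\delta>0$ and all sufficiently large $\kappa$,
\begin{equation}\label{cond}
\int\big(\kappa^2\Gamma(\psi)+\kappa|X_0\psi|\big)v^2\le\delta\big(\E(v)+\|v\|^2\big)+e^\kappa\int Vv^2,\qquad v\in C_0^\infty(U).
\end{equation}
Then $L$ is hypoelliptic.
\end{theorem}

We record two applications. For the first, write $x=(\tilde x,\hat x)\in\R^m\times\R^{n-m}$ with $1\le m<n$, and recall the Koike functional $\mu(t,g)=\sup_{|z|\le t}g(z)(t-|z|)$.

\begin{corollary}\label{GRU}
Suppose that $A(x)$ is comparable, as a quadratic form on $\R^n$, to the diagonal matrix with entries $1,\dots,1,\lambda_{m+1}(\tilde x),\dots,\lambda_n(\tilde x)$, where $\lambda_j(\tilde x)>0$ for $\tilde x\ne0$. Put $\lambda_+=\max_j\lambda_j$ and $\lambda_-=\min_j\lambda_j$. Suppose that $|b_j(x)|\le\beta(\tilde x)$ for $j>m$, where $\beta$ is locally bounded. If
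\begin{equation}\label{koike}
\lim_{\tilde x\to0}\Big[\mu\big(|\tilde x|,\sqrt{\lambda_+}\big)+\mu\big(|\tilde x|,\sqrt\beta\big)^2\Big]\ln\lambda_-(\tilde x)=0,
\end{equation}
then $L$ is hypoelliptic.
\end{corollary}

For $b=0$ this is the sufficiency part of the main theorem of \cite{KoSa}, with the subordinate hypothesis and all differential inequalities removed. For a subunit drift we may take $\beta=C\sqrt{\lambda_+}$. The second term in \eqref{koike} is then dominated by the first, because $\mu(t,\sqrt g)^2\le t\,\mu(t,g)$. So every smooth subunit drift may be added, which settles the case singled out in the third problem of \cite{KoSa}.

For the second application, let $V_k$ be the sum of $\det(Y_1,\dots,Y_n)^2$ over all $n$-tuples of brackets of $X_0,\dots,X_n$ of length at most $k$.

\begin{corollary}\label{HYPER}
Let $\phi\in C^\infty(\Omega)$ satisfy $\Gamma(\phi)>0$ where $\phi=0$. Suppose that, for some $k$, we have $V_k>0$ where $\phi\neq0$, and $\phi\ln V_k\to0$ locally uniformly as $\phi\to0$. Then $L$ is hypoelliptic.
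\end{corollary}

Bell and Mohammed \cite{BeMo} proved this for sums of squares with drift under the assumption $V_k\ge\exp(-|\phi|^{-p})$ with $p<1$.

\subsection{Summary of the steps}

\begin{enumerate}
\item Given a point and an integer $S$, we modify $L$ away from the point so that it has an inverse $G$ bounded on $H^s$ for $|s|\le S$, and also in the $L^1$ and supremum norms. The neighbourhood on which $L$ is unchanged shrinks as $S$ grows.
\item If solutions at scale $r$ are $C^\alpha$, interpolation with the $L^1$ bound shows that $G$ gains about $\alpha/2$ derivatives in $L^2$ between sets at distance $2r$.
\item A second interpolation gives half of this gain on every $H^s$ with $|s|<S/2$. The fraction does not depend on $S$.
\item The gains add up across concentric shells. A ball of radius $d$ holds about $d/r$ shells, so the total gain is about $d\alpha/r$.
\item For Theorem \ref{WEIGHT} we obtain the gain in step (2) by comparing $G$ with the inverse of an operator that has the large potential $e^\kappa V$.
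\end{enumerate}

\section{A local inverse and its off-diagonal regularity}\label{inv}

Fix a point of $\Omega$ at which $L$ is not totally degenerate, and take it as the origin. We multiply the coefficients by a nonnegative cutoff function equal to $1$ near $0$, and regard the result as an operator on the torus $\T^n$. We still call it $L$. We write $B_\rho=B(0,\rho)$, and $\chi\prec\chi'$ means that $\chi'=1$ near $\supp\chi$.

\subsection{Preliminaries}

We have $\|X_iv\|^2\le C\E(v)$ for $1\le i\le n$, and integration by parts gives
\begin{equation}\label{energy}
\E(v)\le(Lv,v)+C\|v\|^2\le C\big(\|Lv\|^2+\|v\|^2\big).
\end{equation}
The next lemma is standard, see \cite{OlRa} and \cite[Section 22.2]{Ho2}. We include its short proof.

\begin{lemma}\label{comm}
If $Q$ is a pseudodifferential operator with symbol in $S^s_{1,0}$, then
\[
\|[L,Q]\Lambda_{-s}v\|^2\le C\big(\E(v)+\|v\|^2\big).
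\]
\end{lemma}

\begin{proof}
By the symbolic calculus there are operators $Q_0,Q_k',Q_k''$ of order $0$ with
\[
[L,Q]\Lambda_{-s}=\sum_kQ_k'X_k+\sum_kQ_k''\sum_{i,j}(\partial_ka_{ij})\partial_i\partial_j\Lambda_{-1}+Q_0.
\]
Only the middle term needs attention. We use Ole\u{\i}nik's inequality
\[
\Big(\sum_{i,j}\partial_ka_{ij}\,\partial_i\partial_jw\Big)^2\le C\sum_l\Gamma(\partial_lw).
\]
To verify it at a point, rotate the indices $i,j,l$ so that $A$ is diagonal there. The bound $|\nabla g|^2\le Cg$ for nonnegative $C^2$ functions, applied to $a_{ii}+a_{jj}\pm2a_{ij}$, gives $|\partial_ka_{ij}|^2\le C(a_{ii}+a_{jj})$, and the inequality follows.

It remains to bound $\sum_l\E(P_lv)$, where $P_l=\partial_l\Lambda_{-1}$. These operators are skew-adjoint and $-\sum_lP_l^2=1-\Lambda_{-2}$. With $L_0=-\nabla^{\tr}A\nabla$ we have
\[
2P_lL_0P_l=P_l^2L_0+L_0P_l^2-[P_l,[P_l,L_0]],
\]
and the double commutator has order $0$. Hence $\sum_l\E(P_lv)=\E(v)+O(\|v\|^2)$.
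\end{proof}

We also need a Caccioppoli inequality in every Sobolev space.

\begin{lemma}\label{cacc}
Let $s\in\R$ and $\theta\prec\chi\prec\chi'$. If $u\in H^{s+2}$ and $Lu=0$ near $\supp\chi$, then
\[
\|[L,\theta]u\|_s\le C\|\chi'u\|_s.
\]
\end{lemma}

\begin{proof}
Put $w=\chi'u$ and $v=\Lambda_s(\chi w)$. Since $L(\chi w)=[L,\chi]w$, the first inequality in \eqref{energy} and Lemma \ref{comm} give
\[
\E(v)\le\big(\chi\Lambda_{2s}[L,\chi]w,w\big)+\tfrac12\E(v)+C\|v\|^2.
\]
The operator $\chi\Lambda_{2s}[L,\chi]$ has order $2s+1$ and a purely imaginary principal symbol. Its symmetric part therefore has order $2s$, and so $\E(v)\le C\|w\|_s^2$. Finally, $[L,\theta]u=[L,\theta](\chi w)$, and $[L,\theta]$ is the sum of $-2\sum_i(\partial_i\theta)X_i$ and a smooth function. Thus $\|[L,\theta]u\|_s^2\le C(\E(v)+\|v\|^2)$.
\end{proof}

\subsection{Construction of the inverse}

\begin{proposition}\label{green}
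Let $S\ge n+5$ be an integer. There are smooth functions $h$ and $W_0$ on $\T^n$, with $\frac12\le h\le\frac32$, $W_0\ge0$ and $W_0=0$ near the origin, such that the following hold for every smooth $W\ge W_0$.
\begin{enumerate}
\item For $v\in H^2$,
\begin{equation}\label{coer}
\big((L+W)v,hv\big)\ge\tfrac12\E(v)+\int\Big(2+\Gamma(h)+\tfrac12(W-W_0)\Big)v^2.
\end{equation}
\item There is an operator $G_W$, bounded on $H^s$ for $|s|\le S$, with $(L+W)G_Wf=f$ for $f\in H^{-S}$ and $G_W(L+W)u=u$ for $u\in H^{2-S}$.
\item $G_W$ is bounded on $L^1$, $L^2$ and $C(\T^n)$, with bounds independent of $W$.
\end{enumerate}
The same statements hold for $L^{\tr}$, with the same $W_0$, another function $h'$, and the operator $G_W^{\tr}$.
\end{proposition}

\begin{proof}
Let $R_s=\Lambda_sL\Lambda_{-s}-L$. By Lemma \ref{comm} there is a constant $K$ such that
\begin{equation}\label{Rs}
\tfrac32\|R_sv\|\,\|v\|\le\tfrac14\E(v)+K\|v\|^2,\qquad s=0,1,\dots,S,
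\end{equation}
and such that the same holds for $L^{\tr}$.

Let $M$ be large. Near the origin put $h=1-M|x|^2$ if $A(0)\ne0$, and $h=1-Mb(0)\cdot x$ if $A(0)=0$. Extend $h$ so that $\frac12\le h\le\frac32$. In both cases $h(0)=1$, $\Gamma(h)(0)=0$, and $L^{\tr}h(0)\to\infty$ as $M\to\infty$. We may therefore fix $M$ so that the inequalities
\begin{equation}\label{hineq}
\tfrac12(L^{\tr}h+ch)+W_0h\ge K+2+\Gamma(h),\qquad (L^{\tr}+W_0)h\ge1
\end{equation}
hold near the origin with $W_0=0$. They then hold everywhere if $W_0\geq0$ is large enough outside a smaller neighbourhood. We construct $h'$ in the same way with $L$ and $L^{\tr}$ interchanged, and enlarge $W_0$ to serve for both.

Integrating the identity $vLv=\frac12L(v^2)+\Gamma(v)+\frac12cv^2$ against $h$, we get
\[
\big((L+W)v,hv\big)=\int h\,\Gamma(v)+\int\Big(\tfrac12(L^{\tr}h+ch)+Wh\Big)v^2.
\]
This proves \eqref{coer}, even with $K+2$ in place of $2$.

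Now let $P_\epsilon=L+W-\epsilon\Delta$ with $\epsilon>0$ small. For smooth $u$ and $v=\Lambda_su$ we have
\[
\Lambda_sP_\epsilon u=P_\epsilon v+R_sv+[\Lambda_s,W]u.
\]
Pair this with $hv$, and use \eqref{Rs} and $(-\epsilon\Delta v,hv)\ge-C\epsilon\|v\|^2$. We obtain $\|u\|\le\frac32\|P_\epsilon u\|$ and
\[
\|u\|_s\le\tfrac32\|P_\epsilon u\|_s+C_W\|u\|_{s-1},\qquad s=1,\dots,S.
\]
By induction $\|u\|_S\le C_W\|P_\epsilon u\|_S$, uniformly in $\epsilon$. The same holds for $P_\epsilon^{\tr}$. So the elliptic operator $P_\epsilon$ is invertible, and by duality and interpolation its inverse is bounded on $H^s$ for $|s|\le S$, uniformly in $\epsilon$.

For small $\epsilon$ we have $P_\epsilon h'\ge\frac12$. Evaluating $P_\epsilon u$ at a positive maximum of $u/h'$ or of $-u/h'$ gives $\|u\|_\infty\le3\|P_\epsilon u\|_\infty$. The same argument applies to $P_\epsilon^{\tr}$ with $h$, so $P_\epsilon^{-1}$ also has norm at most $3$ on $L^1$.

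Finally, $P_\epsilon^{-1}-P_{\epsilon'}^{-1}=(\epsilon-\epsilon')P_\epsilon^{-1}\Delta P_{\epsilon'}^{-1}$. Hence for smooth $f$ the functions $P_\epsilon^{-1}f$ converge in $H^{S-2}\subset C^2$ as $\epsilon\to0$. The limit $G_Wf$ inherits all the bounds above. The identities in (2) hold for smooth functions by passage to the limit, and in general by density.
\end{proof}

\subsection{Addition of small gains}

Let $N\ge1$ be an integer. Take $S=2N+n+5$ and $G=G_{W_0}$. Let $d>0$ be any number so small that, in $B_{4d}$, we have $W_0=0$ and $L$ is the original operator. Let $\Pi_j$, $j\ge0$, be smooth Littlewood--Paley projections on $\T^n$.

\begin{definition}
Let $0<\gamma\le1$ and $r>0$. We say that $G$ \emph{gains $\gamma$ at distance $r$} if
\[
\|\Pi_j\chi_1G\chi_0\|_{L^2\to L^2}\le C2^{-\gamma j},\qquad j\ge0,
\]
whenever $\chi_0,\chi_1\in C_0^\infty(B_{3d})$ have supports at distance at least $2r$. The constant may depend on $\chi_0$ and $\chi_1$.
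\end{definition}

\begin{proposition}\label{add}
Suppose that $G$ gains $\gamma$ at distance $r$, and that $\gamma d\ge30Nr$. If $u\in H^{1-N}_{\rm loc}(B_{4d})$ and $Lu\in H^s_{\rm loc}(B_{4d})$ with $|s|\le N$, then $u$ is of class $H^s$ near the origin.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $T=\chi_1G\chi_0$ be as in the definition. Since $T$ is bounded on $H^S$ and on $H^{-S}$, the norm of $\Pi_jT\Pi_k$ on $L^2$ is at most $C2^{-S|j-k|}$. It is also at most $C2^{-\gamma j}$. Taking the geometric mean, we find
\[
2^{j(t+\gamma/2)}\,\|\Pi_jT\Pi_k\|_{L^2\to L^2}\,2^{-kt}\le C2^{-(S/2-|t|)|j-k|}.
\]
By Schur's test,
\begin{equation}\label{shift}
T:H^t\to H^{t+\gamma/2}\quad\text{is bounded for }|t|\le N.
\end{equation}

\emph{Step 2.} Let $g$ be smooth and supported in the annulus $\{2d<|x|<3d\}$, and put $w=Gg$. Then $w\in H^S$ and $Lw=0$ in $B_{2d}$. For each $\rho>r$ choose $\eta_\rho\in C_0^\infty(B_\rho)$ equal to $1$ on $B_{\rho-r}$. We claim that
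\begin{equation}\label{shell}
\|\eta_{\rho-6r}w\|_{t+\gamma/2}\le C\|\eta_\rho w\|_t,\qquad d\le\rho\le2d,\quad|t|\le N,
\end{equation}
with $C$ independent of $g$.

Indeed, let $\theta=\eta_{\rho-2r}$. Then $(L+W_0)(\theta w)=[L,\theta]w$, so $\theta w=G[L,\theta]w$. Choose $\chi_0$ supported in $\{\rho-4r<|x|<\rho\}$ and equal to $1$ near $\supp\nabla\theta$. Then
\[
\eta_{\rho-6r}w=\big(\eta_{\rho-6r}G\chi_0\big)[L,\theta]w.
\]
The claim follows from \eqref{shift} and Lemma \ref{cacc}, applied with $\theta\prec\eta_{\rho-r}\prec\eta_\rho$.

Let $k=\lceil4N/\gamma\rceil$. Then $k\le5N/\gamma$, so $6rk\le d$. We apply \eqref{shell} $k$ times, starting from $\rho=2d$ and $t=-N$. With $\eta=\eta_{2d-6rk}$ we get
\[
\|\eta\,Gg\|_N\le C\|Gg\|_{-N}\le C\|g\|_{-N}.
\]
By mollification, $Gg$ is of class $H^N$ near the origin for every $g\in H^{-N}$ with compact support in the annulus.

\emph{Step 3.} Choose $\theta\in C_0^\infty(B_{3d})$ equal to $1$ on $B_{5d/2}$. Since $\theta u\in H^{2-S}$, we have
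\[
\theta u=G(\theta Lu)+G[L,\theta]u.
\]
The first term lies in $H^s$. The distribution $[L,\theta]u$ lies in $H^{-N}$ and is supported in the annulus. By Step 2 the second term is of class $H^N$ near the origin.
\end{proof}

Every distribution has finite order near a given point. So Proposition \ref{add} gives the following criterion.

\begin{corollary}\label{crit}
Let $L$ be nowhere totally degenerate. Suppose that at each point of $\Omega$, for each $N$ and each sufficiently small $d$, the operator $G$ gains $\gamma$ at distance $r$ for some pair with $\gamma d\ge30Nr$. Then $Lu\in H^s_{\rm loc}$ implies $u\in H^s_{\rm loc}$, on every open subset of $\Omega$ and for every $s$. In particular $L$ is hypoelliptic.
\end{corollary}

\section{Proof of Theorem \ref{HOL}}

\subsection{Sufficiency}

If (1) holds, then $\alpha_U(r)=\sigma_U(r)=1$, so (2) and (3) hold. For the other implications we verify the hypothesis of Corollary \ref{crit}. Fix a point, taken as the origin, and a neighbourhood $U\Subset\Omega$ of it. Let $N$, $G$ and $d$ be as in Section \ref{inv}, with $B_{4d}\subset U$.

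Let $r\le d$, and let $T=\chi_1G\chi_0$, where $\chi_0,\chi_1\in C_0^\infty(B_{3d})$ have supports at distance at least $2r$. The basic observation is that
\begin{equation}\label{solves}
L(G\chi_0f)=0\quad\text{in }B(x,r)\qquad\text{for every }x\in\supp\chi_1.
\end{equation}

\emph{(3) implies (1).} Choose $r\le d$ and $\gamma<\sigma_U(r)$ with $\gamma d\ge30Nr$. By \eqref{solves}, $T$ maps $L^2$ into $H^\gamma$, and it is bounded by the closed graph theorem. So $G$ gains $\gamma$ at distance $r$, and Corollary \ref{crit} applies. It also gives the assertion about $H^s_{\rm loc}$.

\emph{(2) implies (1).} Choose $r\le d$ and $\alpha<\alpha_U(r)$ with $\alpha d\ge60Nr$. Since $G$ preserves $C(\T^n)$, \eqref{solves} and the closed graph theorem give
\begin{equation}\label{apriori}
\|Tf\|_{C^\alpha}\le C\|f\|_\infty,\qquad f\in C(\T^n).
\end{equation}
The operator $\Pi_jT$ has finite rank on $L^2$. Let $k_j(x,y)$ be its kernel. From \eqref{apriori} and the $L^1$ bound for $G$ we obtain
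\[
\sup_x\int|k_j(x,y)|\,dy\le C2^{-\alpha j},\qquad\operatorname*{ess\,sup}_y\int|k_j(x,y)|\,dx\le C.
\]
By Schur's test, $G$ gains $\alpha/2$ at distance $r$, and Corollary \ref{crit} applies.

\emph{(1) is equivalent to (4).} Suppose that $L$ is hypoelliptic, and let $r=d/(30N)$. For $f\in H^{-1}$ the distribution $G\chi_1f$ solves $Lu=0$ near $\supp\chi_0$, so it is smooth there. By the closed graph theorem, $\chi_0G\chi_1$ is bounded from $H^{-1}$ to $L^2$. Hence $\chi_1G^{\tr}\chi_0$ is bounded from $L^2$ to $H^1$. So $G^{\tr}$ gains $1$ at distance $r$, and Corollary \ref{crit} applies to $L^{\tr}$. The converse follows by symmetry. \qed

\begin{remark}
It is enough to know \eqref{apriori} for smooth $f$, and then $G\chi_0f\in C^2$. So in place of (2) one may verify an a priori interior H\"older estimate for $C^2$ solutions in terms of their supremum norm. This makes the maximum principle and couplings of diffusions available as methods for proving hypoellipticity.
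\end{remark}

\subsection{Sharpness}

\begin{proof}[Proof of Proposition \ref{sharp}]
Put $f(x_1)=e^{-1/|x_1|}$. Since $x_1\ln f(x_1)$ does not tend to $0$, the operator is not hypoelliptic by the theorem of Kusuoka and Stroock \cite{KuStr} quoted in the introduction.

Let $u$ be a continuous solution in $B(x^0,r)$, normalized so that $|u|\le1$ in $B(x^0,0.9r)$. Constants below may depend on $r$. We first estimate differences in the variables $x'=(x_2,x_3)$. Mollification in $x'$ produces $C^2$ solutions, so for this purpose we may assume that $u\in C^2$.

For small $e\in\R^2\setminus\{0\}$ put
\[
w(x)=u(x_1,x'+e)-u(x),\qquad a=\frac{4}{\ln(1/|e|)}.
\]
Then $Lw=0$ and $f(a)=|e|^{1/4}$. Let $z\in B(x^0,0.8r)$ with $|z_1|\ge a$. On the box centred at $z$ with sides $a^2$, $a^2$ and $a^2f(z_1)$, the rescaled equation is uniformly elliptic with uniformly Lipschitz coefficients. Hence $|\nabla u(z)|\le Ca^{-2}/f(a)$. It follows that $|w|\le C|e|^{1/2}$ at the points of $B(x^0,0.7r)$ with $|x_1|\ge a$.

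Now let $p\in B(x^0,r/2)$ with $|p_1|<a$. On the box given by $|x_1|\le a$, $|x_2-p_2|\le r/8$ and $|x_3-p_3|\le r/8$, the function
\[
\Phi=\cos\frac{x_1}{a}\Big(\cosh\frac{x_2-p_2}{a}+\cosh\frac{x_3-p_3}{a}\Big)
\]
is positive and satisfies $L\Phi\ge0$. On the faces where $|x_j-p_j|=r/8$ we have $\Phi\ge\frac14e^{r/(8a)}$. The maximum principle, which holds because $a_{11}=1$, gives
\[
|w(p)|\le C|e|^{1/2}+8e^{-r/(8a)}\Phi(p)\le C|e|^{r/32}.
\]
So $u$ is H\"older continuous in $x'$ on $B(x^0,r/2)$, with exponent $\alpha=r/32$.

Finally, let $u^\rho$ be the mollification of $u$ in $x'$ at scale $\rho$. On compact subsets of $B(x^0,r/2)$ we have $|u^\rho-u|\le C\rho^\alpha$, and the equation gives $|\partial_1^2u^\rho|\le C\rho^{\alpha-2}$. Hence the second differences of $u$ in $x_1$ with step $\rho$ are $O(\rho^\alpha)$. Since $\alpha<1$, it follows that $u\in C^\alpha_{\rm loc}(B(x^0,r/2))$.
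\end{proof}

\section{Proof of Theorem \ref{WEIGHT} and its corollaries}

\begin{proof}[Proof of Theorem \ref{WEIGHT}]
Fix a point and pass to the torus as in Section \ref{inv}. We multiply $V$ by a nonnegative cutoff function $\zeta$ which equals $1$ near the origin and has sufficiently small support. By \eqref{energy} we have $\|L(\zeta u)\|\le C(\|Lu\|+\|u\|)$. So the new function $V$ satisfies
\begin{equation}\label{mult}
\|Vu\|_\varepsilon\le C(\|Lu\|+\|u\|),\qquad u\in H^2(\T^n).
\end{equation}
The exponent $\varepsilon$ is now fixed. Let $N$, $G$ and $d$ be as in Section \ref{inv}, with $\zeta=1$ on $B_{4d}$. By Corollary \ref{crit}, it suffices to show that $G$ gains $\varepsilon/3$ at every distance $r\le d$.

Let $\chi_0,\chi_1\in C_0^\infty(B_{3d})$ have supports at distance at least $2r$. Using a partition of unity, we may assume that $\psi=1$ on $\supp\chi_1$, where $\psi$ and $U$ are as in the theorem and $U\subset B_{4d}\setminus\supp\chi_0$. Apply \eqref{cond} to the product of $v$ with a fixed cutoff function that is supported in $U$, has values in $[0,1]$, and equals $1$ on $\supp\psi$. Taking $\delta$ small, we get for large $\kappa$
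\begin{equation}\label{cond2}
\int\big(\kappa^2\Gamma(\psi)+\kappa|X_0\psi|\big)v^2\le\tfrac14\big(\E(v)+\|v\|^2\big)+e^\kappa\int Vv^2,\qquad v\in H^2(\T^n).
\end{equation}

Let $W=W_0+4e^\kappa V$. For smooth $f$ put $u=G_W\chi_0f\in H^S$ and $v=e^{\kappa\psi}u$. Since $\psi=0$ on $\supp\chi_0$, the function $v$ solves
\[
(L+W)v+2\kappa\Gamma(\psi,v)+\kappa\dv(A\nabla\psi)v-\kappa^2\Gamma(\psi)v-\kappa(X_0\psi)v=\chi_0f.
\]
We pair this with $hv$ and integrate by parts, obtaining
\[
(\chi_0f,hv)=\big((L+W)v,hv\big)-\int\Big(h\kappa^2\Gamma(\psi)+h\kappa X_0\psi+\kappa\Gamma(\psi,h)\Big)v^2.
\]
Since $\kappa|\Gamma(\psi,h)|\le\frac14\kappa^2\Gamma(\psi)+\Gamma(h)$, the expression in parentheses under the integral is at most
\[
2\big(\kappa^2\Gamma(\psi)+\kappa|X_0\psi|\big)+\Gamma(h).
\]
By \eqref{coer} and \eqref{cond2} we conclude that $(\chi_0f,hv)\ge\|v\|^2$. Therefore
\begin{equation}\label{small}
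\|\chi_1u\|\le Ce^{-\kappa}\|f\|.
\end{equation}
Here and below the constants do not depend on $\kappa$.

On the other hand, $\|u\|\le C\|f\|$ by Proposition \ref{green}(3), and so $\|Lu\|\le Ce^\kappa\|f\|$. By \eqref{mult}, $\|Vu\|_\varepsilon\le Ce^\kappa\|f\|$. Since $G\chi_0f-u=4e^\kappa G(Vu)$ and $G$ is bounded on $H^\varepsilon$,
\[
\|G\chi_0f-u\|_\varepsilon\le Ce^{2\kappa}\|f\|.
\]
Together with \eqref{small} this gives
\[
\|\Pi_j\chi_1G\chi_0f\|\le C\big(e^{-\kappa}+2^{-\varepsilon j}e^{2\kappa}\big)\|f\|.
\]
For large $j$ we choose $\kappa$ with $e^{3\kappa}=2^{\varepsilon j}$. This shows that $G$ gains $\varepsilon/3$ at distance $r$.
\end{proof}

Near a point where $V>0$, condition \eqref{cond} holds for every $\psi$ with small support. So only the zeros of $V$ need to be examined.

\begin{proof}[Proof of Corollary \ref{GRU}]
Put $D(\tilde x)=\prod_{j>m}a_{jj}(\tilde x,0)$ and $V=D^2$. The function $D$ is smooth and comparable to $\prod_j\lambda_j$. Locally $D^2|\nabla u|^2\le C\Gamma(u)$, so $V$ is a subelliptic multiplier by \eqref{energy}. We may assume that $D(0)=0$, and consider a point with $\tilde x=0$.

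Take $\psi=\psi_1(\tilde x)\psi_2(\hat x)$ with $\psi_1=1$ near $0$, and take $U\subset\{|\tilde x|<1\}$. Since $V$ is bounded below on $\supp\nabla\psi_1$,
\[
\kappa^2\Gamma(\psi)+\kappa|X_0\psi|\le C(\kappa^2V+g),\qquad g=\kappa^2\lambda_++\kappa\beta.
\]
We estimate $\int gv^2$ by the Hardy inequality argument of \cite{KoSa}. Let $\nu=\chi(e^{\kappa/5}D)$, where $\chi$ is a smooth cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Where $\nu$ is not locally equal to $1$ we have $D\ge e^{-\kappa/5}$. Hence for large $\kappa$,
\begin{equation}\label{out}
|\nabla\nu|^2+g(1-\nu)^2\le Ce^{4\kappa/5}V\qquad\text{in }U.
\end{equation}

Let $\tilde z$ be a point of largest norm $t$ in the set $\{|\tilde x|\le1:D(\tilde x)\le2e^{-\kappa/5}\}$. Then $t\to0$ as $\kappa\to\infty$, and $\kappa\le C|\ln\lambda_-(\tilde z)|$. The function $\nu v$ vanishes for $|\tilde x|>t$. Hardy's inequality in the ball of radius $t$ in $\R^m$ states that $\int\varphi^2(t-|\tilde x|)^{-2}\le4\int|\nabla\varphi|^2$ for $\varphi\in H_0^1$. It gives
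\[
\int g(\nu v)^2\le4\Big[\kappa^2\mu\big(t,\sqrt{\lambda_+}\big)^2+\kappa\mu\big(t,\sqrt\beta\big)^2\Big]\int|\nabla_{\tilde x}(\nu v)|^2.
\]
The bracket tends to $0$ by \eqref{koike}. Since $|\nabla_{\tilde x}v|^2\le C\Gamma(v)$, this and \eqref{out} yield
\[
\int gv^2\le o(1)\,\E(v)+Ce^{4\kappa/5}\int Vv^2,
\]
and \eqref{cond} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{HYPER}]
We use the following estimate from the proof of the bracket theorem, which does not require the brackets to span; see \cite{OlRa} and \cite[Section 22.2]{Ho2}. For every iterated bracket $Y$ of $X_0,\dots,X_n$ there is $\varepsilon>0$ such that
\[
\|Yu\|_{\varepsilon-1}\le C(\|Lu\|+\|u\|)
\]
for smooth $u$ supported in a fixed compact set. By Cramer's rule, each $V_k\partial_l$ is a combination of brackets with smooth coefficients. So $V=V_k$ is a subelliptic multiplier. The hypotheses also imply that $L$ is nowhere totally degenerate.

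Let $U$ be a small neighbourhood of a point where $\phi=0$. The field $X=\Gamma(\phi)^{-1}A\nabla\phi\cdot\nabla$ satisfies $X\phi=1$ and $|Xv|^2\le C\Gamma(v)$. Integration along its flow gives, for small $w>0$,
\[
\|v\|^2\le Cw^2\E(v)+C\int_{|\phi|\ge w}v^2,\qquad v\in C_0^\infty(U).
\]
Take $w=\eta/\kappa$ with $\eta>0$ fixed. For large $\kappa$ the hypothesis gives $V\ge e^{-\kappa/2}$ on $U\cap\{|\phi|\ge w\}$. Hence
\[
\kappa^2\|v\|^2\le C\eta^2\E(v)+C\kappa^2e^{\kappa/2}\int Vv^2.
\]
Since $\eta$ is arbitrary, \eqref{cond} holds for every $\psi\in C_0^\infty(U)$.
\end{proof}

\section{Proof of Theorem \ref{PLANE}}

\subsection{Sufficiency}

We prove that (3) implies (2). Condition (3) does not involve $c$, so it suffices to show that $L$ is hypoelliptic. Put
\[
V=\sum_{0\le i<j\le2}\det(X_i,X_j)^2.
\]

\begin{lemma}
The function $V$ is a subelliptic multiplier, with $\varepsilon=\frac12$.
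\end{lemma}

\begin{proof}
We may work on the torus. By \eqref{energy}, $\|X_iu\|\le C(\|Lu\|+\|u\|)$ for $i=1,2$. To treat the drift, let $Q=\Lambda_{-1}X_0$, which has order $0$. Lemma \ref{comm} and \eqref{energy} give $\|LQu\|\le C(\|Lu\|+\|u\|)$. Hence $\E(u)$ and $\E(Qu)$ are both at most $C(\|Lu\|^2+\|u\|^2)$, and
\[
\|X_0u\|_{-1/2}^2=(X_0u,Qu)=(Lu-cu,Qu)-\int\Gamma(u,Qu)\le C\big(\|Lu\|^2+\|u\|^2\big).
\]
By Cramer's rule, $V\partial_1$ and $V\partial_2$ are combinations of $X_0,X_1,X_2$ with smooth coefficients. So $\|\nabla(Vu)\|_{-1/2}\le C(\|Lu\|+\|u\|)$, which proves the lemma.
\end{proof}

Fix $x\in\Omega$. One of the fields $X_0,X_1,X_2$, say $X$, is nonzero at $x$. Choose local coordinates $(t,y)$ centred at $x$ with $X=\partial_t$. The forms $dy$ and $\det(X,\cdot)$ have the same kernel, so they are smooth multiples of each other. Consequently
\begin{equation}\label{transv}
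|X_iy|\le C\sqrt V,\qquad i=0,1,2.
\end{equation}
If $V$ vanished on an interval of the curve $\{y=0\}$, that interval would be an invariant arc. So there are $t_-<0<t_+$, arbitrarily close to $0$, with $V(t_\pm,0)>0$.

Let $\psi=\psi_1(t)\psi_2(y)$, where both factors are cutoff functions equal to $1$ near $0$. We choose $\psi_1'$ supported so close to $\{t_-,t_+\}$, and $\psi_2$ so close to $0$, that $V>0$ on $\supp\psi_1'\times\supp\psi_2$. Together with \eqref{transv} this gives $|X_i\psi|\le C\sqrt V$ for $i=0,1,2$. Since $\Gamma(\psi)=\sum_{i=1}^2\partial_i\psi\,X_i\psi$, we have for each $\delta>0$ and all large $\kappa$
\[
\kappa^2\Gamma(\psi)+\kappa|X_0\psi|\le C\kappa^2\sqrt V\le\delta+\frac{C^2\kappa^4}{4\delta}V\le\delta+e^\kappa V.
\]
Thus \eqref{cond} holds, and $L$ is hypoelliptic by Theorem \ref{WEIGHT}.

\subsection{Necessity}

Suppose that $L$ is totally degenerate at $x_0$. The Dirac mass at $x_0$ then satisfies $L\delta_{x_0}=(c-\dv b)(x_0)\,\delta_{x_0}$. So $L+q$ fails to be hypoelliptic for a suitable constant $q$. This shows that (2) implies (1).

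It remains to prove that (1) implies (3). The construction is the classical one, compare \cite{Der,OlRa,Ama}. Suppose that $L$ is nowhere totally degenerate and has an invariant arc. Locally the arc is an integral curve of a nonvanishing smooth field. So after shrinking it we may take it to be $\{y=0\}$ in smooth coordinates $(t,y)$. Along the arc we have $A\nabla y=0$ and $X_0y=0$.

Write $A\nabla y=yZ$ with $Z$ a smooth vector function. Since $y\,Z\cdot\nabla y=\Gamma(y)\ge0$, we have $Z\cdot\nabla y=0$ on the arc. Hence $\dv(A\nabla y)=0$ there. The formula
\[
L^{\tr}(yw)=yL^{\tr}w-2\Gamma(y,w)-\big(\dv(A\nabla y)+X_0y\big)w
\]
now shows that $L^{\tr}$ preserves the functions that vanish on the arc. Therefore
\[
(L^{\tr}\varphi)(t,0)=\ell\big[\varphi(\cdot,0)\big](t)
\]
for an ordinary differential operator $\ell$ of order at most two.

The coefficient of $\partial_t^2$ in $\ell$ is $-\Gamma(t)$, which is nonzero at every point of the arc where $A\ne0$. If instead $A$ vanishes on the whole arc, then so does $\nabla A$, and $\ell$ is a first order operator with leading coefficient $-X_0t\ne0$. In either case $\ell^{\tr}g=0$ has a nonzero smooth solution on some subarc. Near that subarc the distribution
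\[
u(\varphi)=\int g(t)\varphi(t,0)\,dt
\]
solves $Lu=0$ and is not smooth. This completes the proof of Theorem \ref{PLANE}. \qed

\section{Open problems}

\subsection{First problem}

For $n\ge3$, Theorem \ref{HOL} characterizes hypoellipticity through the solutions of $Lu=0$. The conditions on the coefficients that we obtain from Theorem \ref{WEIGHT} are only shown to be sufficient.

\begin{problem}
For a general operator \eqref{L} with $n\ge3$, determine the behaviour of $\alpha_U(r)/r$ as $r\to0$ directly from the coefficients.
\end{problem}

\subsection{Second problem}

A real second order operator can be hypoelliptic although its characteristic form has different signs at different points; see Kannai \cite{Kan} and Beals and Fefferman \cite{BeFe}. Such an operator need not be locally solvable, so there can be no direct analogue of Proposition \ref{green}.

\begin{problem}
Extend Theorem \ref{PLANE} to operators with smooth coefficients whose characteristic form changes sign.
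\end{problem}

\subsection{Third problem}

At a totally degenerate point hypoellipticity can depend on the zero order term. If $b=0$ and $c=0$, such a point is an obstruction, because the Dirac mass there is a null solution.

\begin{problem}
Suppose that $c=0$ and that $b$ is arbitrary. Can $L$ be hypoelliptic near a totally degenerate point?
\end{problem}

\begin{thebibliography}{KoRiSaSh}

\bibitem[Agm]{Agm} \textsc{S. Agmon}, \textit{Lectures on exponential decay of solutions of second-order elliptic equations}, Mathematical Notes \textbf{29}, Princeton University Press, 1982.

\bibitem[AkKoRi]{AkKoRi} \textsc{T. Akhunov, L. Korobenko and C. Rios}, \textit{Hypoellipticity of Fedi\u{\i}'s type operators under Morimoto's logarithmic condition}, J. Pseudo-Differ. Oper. Appl. \textbf{10} (2019), 649--688.

\bibitem[Ama]{Ama} \textsc{K. Amano}, \textit{A necessary condition for hypoellipticity of degenerate elliptic-parabolic operators}, Tokyo J. Math. \textbf{2} (1979), 111--120.

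\bibitem[BeFe]{BeFe} \textsc{R. Beals and C. Fefferman}, \textit{On hypoellipticity of second order operators}, Comm. Partial Differential Equations \textbf{1} (1976), 73--85.

\bibitem[BeMo]{BeMo} \textsc{D. Bell and S.-E. A. Mohammed}, \textit{An extension of H\"ormander's theorem for infinitely degenerate second-order operators}, Duke Math. J. \textbf{78} (1995), 453--475.

\bibitem[Chr]{Chr} \textsc{M. Christ}, \textit{Hypoellipticity in the infinitely degenerate regime}, in Complex Analysis and Geometry, Ohio State Univ. Math. Res. Inst. Publ. \textbf{9}, de Gruyter, 2001, 59--84.

\bibitem[Chr2]{Chr2} \textsc{M. Christ}, \textit{Hypoellipticity: geometrization and speculation}, \texttt{arXiv:math/9801142}.

\bibitem[Der]{Der} \textsc{M. Derridj}, \textit{Un probl\`eme aux limites pour une classe d'op\'erateurs du second ordre hypoelliptiques}, Ann. Inst. Fourier \textbf{21} (1971), 99--148.

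\bibitem[Fe]{Fe} \textsc{V. S. Fedi\u{\i}}, \textit{On a criterion for hypoellipticity}, Math. USSR Sbornik \textbf{14} (1971), 15--45.

\bibitem[FePh]{FePh} \textsc{C. Fefferman and D. H. Phong}, \textit{Subelliptic eigenvalue problems}, in Conference on Harmonic Analysis in Honor of Antoni Zygmund, Wadsworth, 1983, 590--606.

\bibitem[FrSp]{FrSp} \textsc{J. Fr\"ohlich and T. Spencer}, \textit{Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Comm. Math. Phys. \textbf{88} (1983), 151--184.

\bibitem[Ho]{Ho} \textsc{L. H\"ormander}, \textit{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967), 147--171.

\bibitem[Ho2]{Ho2} \textsc{L. H\"ormander}, \textit{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem[Hos]{Hos} \textsc{T. Hoshiro}, \textit{Hypoellipticity for infinitely degenerate elliptic and parabolic operators of second order}, J. Math. Kyoto Univ. \textbf{28} (1988), 615--632.

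\bibitem[Kan]{Kan} \textsc{Y. Kannai}, \textit{An unsolvable hypoelliptic differential operator}, Israel J. Math. \textbf{9} (1971), 306--315.

\bibitem[Koh]{Koh} \textsc{J. J. Kohn}, \textit{Hypoellipticity of some degenerate subelliptic operators}, J. Funct. Anal. \textbf{159} (1998), 203--216.

\bibitem[Koh2]{Koh2} \textsc{J. J. Kohn}, \textit{Subellipticity of the $\bar\partial$-Neumann problem on pseudo-convex domains: sufficient conditions}, Acta Math. \textbf{142} (1979), 79--122.

\bibitem[KoNi]{KoNi} \textsc{J. J. Kohn and L. Nirenberg}, \textit{Degenerate elliptic-parabolic equations of second order}, Comm. Pure Appl. Math. \textbf{20} (1967), 797--872.

\bibitem[Koi]{Koi} \textsc{M. Koike}, \textit{A note on hypoellipticity of degenerate elliptic operators}, Publ. RIMS, Kyoto Univ. \textbf{27} (1991), 995--1000.

\bibitem[KoRi]{KoRi} \textsc{L. Korobenko and C. Rios}, \textit{Hypoellipticity of a class of infinitely degenerate second order operators and systems}, \texttt{arXiv:1301.2339}.

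\bibitem[KoRiSaSh]{KoRiSaSh} \textsc{L. Korobenko, C. Rios, E. Sawyer and R. Shen}, \textit{Local boundedness, maximum principles, and continuity of solutions to infinitely degenerate elliptic equations with rough coefficients}, Mem. Amer. Math. Soc. \textbf{269} (2021), no. 1311.

\bibitem[KoSa]{KoSa} \textsc{L. Korobenko and E. Sawyer}, \textit{Sums of squares III: hypoellipticity in the infinitely degenerate regime}, \texttt{arXiv:2107.12451}.

\bibitem[KuStr]{KuStr} \textsc{S. Kusuoka and D. Stroock}, \textit{Applications of the Malliavin calculus II}, J. Fac. Sci. Univ. Tokyo \textbf{32} (1985), 1--76.

\bibitem[Mor]{Mor} \textsc{Y. Morimoto}, \textit{A criterion for hypoellipticity of second order differential operators}, Osaka J. Math. \textbf{24} (1987), 651--675.

\bibitem[MoMo]{MoMo} \textsc{Y. Morimoto and T. Morioka}, \textit{The positivity of Schr\"odinger operators and the hypoellipticity of second order degenerate elliptic operators}, Bull. Sci. Math. \textbf{121} (1997), 507--547.

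\bibitem[OlRa]{OlRa} \textsc{O. A. Ole\u{\i}nik and E. V. Radkevi\v{c}}, \textit{Second order equations with nonnegative characteristic form}, Plenum Press, 1973.

\end{thebibliography}
\end{document}
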